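\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{prob}[thm]{Problem}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\CP}{\mathbb CP}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cB}{\mathcal B}
\newcommand{\bH}{\bar H}
\newcommand{\e}{\epsilon}

\begin{document}
\setcounter{section}{-1}

\title[Singular fibres of collapsing manifolds]{Singular fibres of collapsing manifolds\\ under a lower curvature bound}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{Primary 53C20, 53C23; Secondary 57P10}
\keywords{collapsing, Alexandrov spaces, soul theorem, Poincar\'e complexes}

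\begin{abstract}
Let Riemannian $n$-manifolds with a lower sectional curvature bound converge to an Alexandrov space. We prove that the fibre over every point of the limit is a Poincar\'e complex, whose normal fibration has a homology sphere as fibre. Neither the dimensions nor the singularities are restricted. In dimension four this sharpens Yamaguchi's structure theorem and solves a problem posed by him: up to homeomorphism, exactly five closed simply connected $4$-manifolds collapse to an interval.
\end{abstract}

\maketitle

\section{Introduction}

A manifold which collapses under a lower bound on the sectional curvature is expected to be fibred over the limit space, with singular fibres over the singular points. Over the regular part this is Yamaguchi's fibration theorem \cite{Y1}. The singular fibres were determined in dimension three by Shioya and Yamaguchi \cite{SY}. They were described in dimension four by Yamaguchi \cite{Y2}, through a classification of the rescaled limits.

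In higher dimensions there are fibration results for limits with mild singularities \cite{F2,JY}. For general limits there are Kapovitch's restrictions on collapsing \cite{K2} and Fujioka's formula for the Euler characteristic \cite{F3}, conjectured by Alesker \cite{Al}. To our knowledge, no earlier result shows that a general singular fibre resembles a closed manifold.

This was left open even in dimension four. By \cite[Theorem 0.9]{Y2}, an orientable $4$-manifold collapsing to an interval is a union of at most four disk bundles, each end being a disk bundle or a gluing of two. Some of the gluings allowed there have Euler characteristic $3$ or $4$, and so are not homotopy equivalent to any closed manifold of dimension less than four. Accordingly, \cite[Problem 13.3]{Y2} asks whether $S^2\times S^2\,\#\,S^2\times S^2$, or a connected sum of three or four copies of $\pm\CP^2$, can collapse to an interval.

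In this paper we treat all dimensions at once. Let $(M_i^n,p_i)$ be complete Riemannian manifolds with $K\ge-1$ converging to $(X,p)$. For small $r$ and large $i$, the closed ball $B(p_i,r)$ is a compact manifold with boundary whose topology does not depend on $r$. Its homotopy type is the \emph{fibre over $p$}.

Recall from \cite{Wa} that a finite complex $B$ is a \emph{Poincar\'e complex of dimension $d$} if there are a rank one local system $\cO$ and a class $\tau\in H_d(B;\cO)$ such that
\[
\cap\,\tau:H^*(B;\cL)\to H_{d-*}(B;\cL\otimes\cO)
\]
is an isomorphism for every local system $\cL$.

\begin{thm}\label{main}
Suppose $\dim X\ge1$. For every $p\in X$ there is $r_p>0$ such that, for $0<r\le r_p$ and all large $i$,
\begin{enumerate}
\item $B(p_i,r)$ is a Poincar\'e complex, of some dimension $d_i<n$;
\item the homotopy fibre of $\partial B(p_i,r)\to B(p_i,r)$ has the integral homology of $S^{n-d_i-1}$.
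\end{enumerate}
\end{thm}

Thus $B(p_i,r)$ behaves homologically like a disk bundle over a closed manifold. We obtain a soul theorem which allows collapsing, and a decomposition into two pieces over an interval.

\begin{cor}\label{cor:soul}
If $K_{M_i}\ge-\kappa_i$ with $\kappa_i\to0$ and $X$ is noncompact, then (1) and (2) also hold for every large $r$ and all $i$ large compared with $r$.
\end{cor}

\begin{cor}\label{cor:int}
If $X$ is a compact interval, then for large $i$ the manifold $M_i^n$ is the union of two domains with common boundary, each satisfying (1) and (2).
\end{cor}

In dimension four the result is sharp.

\begin{thm}\label{four}
Let closed $4$-manifolds $M_i$ with $K\ge-1$ collapse to an interval. Then $\chi(M_i)\le4$ for large $i$. If $M_i$ is simply connected, it is homeomorphic to one of
\[
S^4,\qquad \CP^2,\qquad S^2\times S^2,\qquad \CP^2\#\CP^2,\qquad \CP^2\#(-\CP^2).
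\]
Each of these five manifolds is a union of two disk bundles and collapses to an interval with $K\ge0$.
\end{thm}

So the answer to \cite[Problem 13.3]{Y2} is negative for all the manifolds named there. Corollary \ref{cor:soul} also removes from the classification in \cite[Theorem 9.1]{Y2} every entry of Euler characteristic at least $3$.

\begin{rem}
One would like $B(p_i,r)$ to be \emph{homeomorphic} to a disk bundle. We do not prove this. In dimension four our results complement the homeomorphism descriptions in \cite{Y2} and do not replace them. Those descriptions are not used below.
\end{rem}

The proof follows the general plan of \cite{SY,Y2}: rescale to obtain a larger nonnegatively curved limit, and study its soul. Instead of classifying that limit, we carry along the induction a statement about convex subcones (Theorem \ref{cone}). This statement decides which boundary faces of a convex set in the limit are boundaries in $M_i$ as well. The construction of Cheeger, Gromoll and Perelman \cite{CG,P2} is then performed with those faces only.

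Soul constructions relative to a boundary stratum appear in \cite{Wo,Sp}. Lifting gradient flows to a collapsing sequence is a technique of \cite{Pt,KPT}. A complex of sheaves on the limit, of the kind used here, was proposed in \cite{Al}.

Section 1 sets up homology groups for the part of $M_i$ over a subset of the limit, and Section 2 states the theorem on cones. Section 3 contains the soul construction and Section 4 the rescaling argument. The two are combined in Section 5, and the results above are deduced in Section 6.

\section{Alexandrov spaces and collapsing sequences}

We write $B(x,r)$ and $U(x,r)$ for closed and open balls, and \emph{short} for $1$-Lipschitz. In a pointed space, $|z|$ is the distance from the base point. In a cone $K(\Sigma)$ with vertex $o$ we put $\langle w,\xi\rangle=|w|\cos\angle(w,\xi)$ for $\xi\in\Sigma$.

\subsection{Alexandrov spaces}
We use the following known facts.

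\smallskip\noindent
{\bf (A1)} (\cite[\S2]{Pt}, \cite{AKP}.) Let $f$ be locally Lipschitz and $\lambda$-concave along geodesics. Its gradient flow is $e^{\lambda t}$-Lipschitz, and its gradient curves are characterized by
\begin{equation}\label{evi}
\tfrac{d}{dt}\tfrac12|z(t)w|^2\le f(z(t))-f(w)+\tfrac\lambda2|z(t)w|^2\quad\text{for all }w.
\end{equation}
Gradient flows of uniformly semiconcave functions pass to Gromov--Hausdorff limits, collapsed or not. If $f$ is concave and has a maximum, \eqref{evi} shows that the flow converges, uniformly on compact sets, to a short retraction onto the maximum set.

\smallskip\noindent
{\bf (A2)} (\cite{PP}, \cite{F1}.) A closed subset $E$ of an Alexandrov space $C$ is \emph{extremal} if, for $q\notin E$, every local minimum point of $d_q|_E$ is critical for $d_q$. If $\emptyset\ne E\ne C$, then $\dim T_zE\le\dim E<\dim C$ for all $z\in E$, and $T_zE$ is isometric to $\R^{\dim E}$ for some $z\in E$.

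\smallskip\noindent
{\bf (A3)} (\cite{PP}, \cite{Wo}.) An extremal subset of codimension one contains a \emph{boundary stratum} $F$, that is, a primitive extremal subset of codimension one. If $C$ has nonnegative curvature, $d_F$ is concave on $C$. (The noncompact case reduces to the compact one by intersecting with large sublevel sets of the Busemann exhaustion.)

\smallskip\noindent
{\bf (A4)} (\cite{P1}, \cite{K1}, \cite[\S7]{Pt}.) Near any point there is a strictly concave function with its maximum at that point. It is a minimum of sums of functions $\varphi\circ d_q$ with $\varphi$ increasing and concave. The same formula defines strictly concave functions along any noncollapsing sequence converging to the space.

\subsection{Models and their homology}
Limits are taken along a nonprincipal ultrafilter $\omega$ on a countable index set, and ``almost all'' refers to $\omega$. We often use the \emph{diagonal principle}: what holds for each fixed $\e>0$ and almost all $i$ also holds with $\e=\e_i$ tending to $0$ slowly enough.

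A \emph{model} is a sequence $(M_i,p_i)$ of complete connected Riemannian $n$-manifolds with $K\ge-\kappa_i$ and $\kappa_i\to0$. Its limit $Y$ is a pointed Alexandrov space of nonnegative curvature. A sequence of models $(M_{j,i})_i$ with limits $Y_j$ forms, under the iterated limit $\lim_j\lim_i$, a model with limit $\lim Y_j$. For $x_i\to x\in Y$ and $r_j\to0$, this gives a \emph{tangent model} $(r_j^{-1}M_i,x_i)$ with limit $T_xY$.

For compact $Q\subset Y$, let $Q_i^\e$ be the open $\e$-neighborhood of sets $Q_i\subset M_i$ converging to $Q$. A \emph{coefficient system} near $Z\subset Y$ is a sequence $\cL=(\cL_i)$ of local systems. For each compact $Q\subset Z$, their domains are required to contain $Q_i^\e$ for some $\e>0$ and almost all $i$.

A \emph{chain} is an element of the ultraproduct $\prod_\omega C_*(M_i;\cL_i)$. We use only singular simplices of diameter less than some $\mu_i\to0$, and subdivide without comment. The \emph{support} of a chain is the closed subset of $Y$ formed by the limits of simplices with nonzero coefficient. Cochains and their supports are defined in the same way.

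For open $W\subset Y$, let $\mathcal C_*(W)$ be the group of chains modulo those whose support misses $W$, and define $\mathcal C^*(W)$ likewise. Chains and cochains can be cut along any partition of the simplices. Together with the diagonal principle, this shows that $\mathcal C_*$ and $\mathcal C^*$ are complexes of flabby sheaves. For $Z$ closed in $W$ we define:
\begin{itemize}
\item $H^*(Z)$, the cohomology of the sections of $\mathcal C^*|_Z$;
\item $\bH_*(Z)$, the homology of the sections of $\mathcal C_*$ over $W$ supported in $Z$;
\item $H_*(Z)$, the same with compact supports.
\end{itemize}
These are the cohomology, Borel--Moore homology and homology \emph{of the part of $M_i$ over $Z$}, not of $Z$ itself. For instance $H^*(Q)=\varinjlim_\e\prod_\omega H^*(Q_i^\e)$ for compact $Q$. A class is \emph{carried} by $Q$ if it comes from $H_*(Q)$.

The usual exact sequences and cap products are available. Since $Y$ is locally compact and finite-dimensional, a map of these complexes which is a quasi-isomorphism on stalks induces isomorphisms of the groups \cite{Br}. By the diagonal principle, $\bH_*(Z)$ is the inverse limit of the groups $\bH_*(V)$ over relatively compact open $V\subset Z$.

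\begin{lem}\label{ghost}
Let $Z'\subset Z$ be closed. If $H_*(Z,Z')=0$ for all coefficient systems near $Z$, then $H^*(Z)\to H^*(Z')$ is an isomorphism for all of them.
\end{lem}

\begin{proof}
Exhaust $(Z,Z')$ by compact pairs $P_j$. Given $\cL$, let $\mathcal R_i$ be the group ring local system on the domain of $\cL_i$. We claim that each $j$ admits a $k$ with the following property: for every $\e$ there is $\e'$ such that
\[
H_*(P_{j,i}^{\e'};\mathcal R_i)\to H_*(P_{k,i}^{\e};\mathcal R_i)
\]
is zero for almost all $i$. Otherwise the diagonal principle gives, for each $k$, a relative cycle $c_k$ in $P_j$ which does not bound in $P_k$. Let $c_k$ take values in the $k$th summand of $\bigoplus_k\mathcal R$, and add a slowly growing number of the $c_k$. The sum is a nonzero class in $H_*(Z,Z')$, a contradiction.

A composite of $q+1$ maps of nonnegative free chain complexes, each zero on homology, is homotopic to a map vanishing in degrees $\le q$ (the usual ghost lemma). Hence the inverse system $H^q(P_j;\cL)$ is pro-zero, and $H^q(Z,Z';\cL)=0$.
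\end{proof}

\subsection{Lifting flows}
A homotopy $\phi_s:Q\to Y$, $0\le s\le1$, of the inclusion of a compact set \emph{lifts} if the following holds. For every $\e>0$ there are $\e'>0$ and, for almost all $i$, homotopies $\phi_{i,s}:Q_i^{\e'}\to M_i$ of the inclusion such that $\phi_{i,s}(z)$ is $\e$-close to $\phi_s(q)$ whenever $z$ is $\e'$-close to $q$.

Concatenations and uniform limits of such homotopies lift. By the diagonal principle, they can be applied to any chain supported in $Q$. In particular, a deformation retraction which lifts on compact sets induces isomorphisms on $H_*$ and $H^*$.

A function on an open subset of $Y$ is \emph{liftable} if it is a limit of functions on $M_i$ which are locally uniformly Lipschitz and semiconcave. Examples are $d_q^2$, the distance from a closed set on its complement, and the functions in (A4). Sums and minima of liftable functions are liftable. Their gradient flows lift by (A1).

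A closed set $C\ni x$ is \emph{tame} in $U(x,r)$, $0<r\le\infty$, if there are homotopies $\rho_{i,s}$ of the inclusions $U(x_i,r_i)\to M_i$, with $x_i\to x$ and $r_i\to r$, satisfying the following. For every sequence $s_i$, the limit of $\rho_{i,s_i}$ is a short map fixing $C\cap U(x,r)$ pointwise; and the limit $\rho$ of $\rho_{i,1}$ takes values in $C$. We denote these limit maps by $\rho_s$.

The maps $\rho_s$ preserve balls centered in $C$. Hence such a ball within $U(x,r)$ has the same $H_*$ and $H^*$ as its intersection with $C$. Tameness passes to limits of models.

Call $C$ \emph{admissible} if there is a chain
\[
Y=C_0\supset C_1\supset\dots\supset C_l=C\ne\emptyset,\qquad C_{j+1}=\{z\in C_j: f_j(z)\ge t_j\},
\]
where $f_j$ is concave on $C_j$ and agrees near $C_{j+1}$ with a liftable function. Such a set is convex, hence an Alexandrov space of nonnegative curvature.

\begin{lem}\label{flow}
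Let $C$ be admissible.
\begin{enumerate}
\item If $g$ is liftable, the gradient flow of $g|_C$ lifts on compact sets, as long as it stays in the domain of $g$.
\item $C$ is tame in a small ball about each of its points.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Assume the assertion for $C_j$. Then the flow on $C_j$ of
\[
g_m=g+m\min(f_j-t_j,0)
\]
lifts near $C_{j+1}$. Along a gradient curve starting in $C_{j+1}$, both $\int|\dot z|^2$ and $m\max(t_j-f_j,0)$ are bounded by the increase of $g$. So as $m\to\infty$ these curves are equicontinuous and approach $C_{j+1}$.

The added term is concave and nonpositive, and it vanishes on $C_{j+1}$. Hence the curves satisfy \eqref{evi} with $g$ in place of $g_m$, for all nearby $w\in C_{j+1}$. They therefore converge uniformly to the gradient curves of $g|_{C_{j+1}}$.

(2) Run the flows of $\min(f_j,t_j)$ on $C_j$ for infinite time, one after another. They are short and fix $C$, so they preserve a small ball about $x\in C$. They lift by (1).
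\end{proof}

\section{Convex subcones}

Consider a model whose limit is a cone $K=K(\Sigma)$, $\Sigma\ne\emptyset$, based at the vertex. Since $d_{p_i}$ has no critical points in fixed annuli,
\begin{equation}\label{ball}
H^*(K)=\textstyle\prod_\omega H^*(B(p_i,1)),\qquad H_*(K)=\prod_\omega H_*(B(p_i,1)).
\end{equation}
Let $T$ be a closed subcone, tame in all of $K$. The dilations form the gradient flow of $|w|^2/2$, so they lift. Hence $\bH_*(T)=\bH_*(T\cap U(o,R))$ for every $R>0$.

We call $T$ \emph{null} if $\bH_*(T)=0$ for all coefficient systems on $K$. An \emph{orientation} of $T$ of dimension $D$ is a class $\tau\in\bH_D(T;\cO)$, with $\cO$ of rank one, such that
\[
\cap\,\tau:H^*(K;\cL)\to\bH_{D-*}(T;\cL\otimes\cO)
\]
is an isomorphism for all $\cL$.

Throughout, $\F$ denotes a sequence of finite prime fields, and $\tau_\F$ the reduction of $\tau$ to $\cO\otimes\F$. We call $\tau_\F$ \emph{decomposable} on an open ball $U$ if its restriction to $T\cap U$ has the form $v\cap\tau'$, with $v\in H^q(U;\F)$, $q>0$, and $\tau'\in\bH_*(T\cap U;\cO\otimes\F)$. The zero class is decomposable. We use the same term for classes on other closed sets.

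\begin{thm}\label{cone}
For every such model and every tame subcone $T$:
\begin{enumerate}
\item $T$ is null or has an orientation.
\item Let $\tau$ be an orientation, $\xi\in\Sigma\cap T$ and $\eta>0$. Then each $\tau_\F$ is indecomposable on $U(R\xi,\eta R)$ for all large $R$.
\item If $T$ is null, every class in $H_*(K;\Z_2)$ is carried by a single point of $T\setminus\{o\}$.
\end{enumerate}
\end{thm}

Theorem \ref{main} will follow from the case $T=\{o\}$. The rest of the statement is needed for the induction.

If $M_i$ converges smoothly to $\R^n$, Theorem \ref{cone} is elementary. Indeed $T$ is then a convex cone, being a short retract. It is oriented if it is a linear subspace, and null otherwise.

\begin{lem}\label{cont}
Let $C\subset Y$ be admissible and $x\in C$.
\begin{enumerate}
\item For small $r$, the groups $H^*(U(x,r))$ and $\bH_*(C\cap U(x,r))$ do not depend on $r$.
\item In a tangent model at $x$, the subcone $T=T_xC$ of $K=T_xY$ is tame, and $H^*(K)$ and $\bH_*(T)$ are the ultraproducts over $j$ of these groups.
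\item Let $E\ni x$ be extremal in $C$. A class in $\bH_*(C\setminus E)$ which is nonzero on every nonempty open set induces a class in $\bH_*(T\setminus T_xE)$ with the same property.
\end{enumerate}
Similarly, if $(K_j,T_j)\to(K,T)$ are cones with tame subcones, then $\bH_*(T)=\prod_\omega\bH_*(T_j)$.
\end{lem}

\begin{proof}
Near $x$, the function $d_x$ has no critical points other than $x$, either on $Y$ or on $C$. The first fact gives the constancy of $H^*$. By the second fact and Lemma \ref{flow}, the set $C\cap\{r'\le d_x\le r\}$ deforms onto its outer boundary by a flow which lifts. So $\bH_*(C\cap\{r'\le d_x<r\})=0$, which proves (1).

A sequence of chains supported in the rescaled copies of $C$ is a chain supported in $T$. Conversely, the homotopies given by tameness move a bounded chain supported in $T$ to one which is supported in $C$ for each $j$, and they are constant on $T$ in the limit. So the group $\bH_*$ of a ball in $T$ and the ultraproduct of the groups of the corresponding balls in $C$ map to each other after a slight shrinking of the balls. Both composites are restriction maps. This proves (2), (3) and the last assertion.
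\end{proof}

Suppose Theorem \ref{cone} holds in a tangent model at $x$. Then by Lemma \ref{cont} there are two possibilities.
\begin{itemize}
\item The point $x$ is \emph{null}: $\bH_*(C\cap U(x,r))=0$ for all coefficients.
\item There is an \emph{orientation at $x$}: a class $\tau_x\in\bH_{D(x)}(C\cap U(x,r);\cO_x)$ such that cap product with $\tau_x$ is an isomorphism on $H^*(U(x,r);\cL)$ for all $\cL$.
\end{itemize}
In the second case Theorem \ref{cone}(2) gives:

\smallskip\noindent
$(*)$ Let $x_t\in C$ converge to $\xi\in\Sigma_xC$ under rescaling by $1/t$, $t\to0$. Then for no $\eta>0$ and no $\F$ is $(\tau_x)_\F$ decomposable on $U(x_t,\eta t)$ for all small $t$.

\section{The soul construction}

In this section $\dim Y\ge1$, and \emph{we assume that Theorem \ref{cone} holds in every tangent model of $Y$}. Our purpose is the following.

\begin{prop}\label{soul}
Let $b\ge0$ be a convex function on $Y$ such that $-b$ is liftable and $C=\{b=0\}$ is nonempty. Then one of the following holds.
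\begin{enumerate}
\item[(a)] $\bH_*(C)=0$ for all coefficient systems on $Y$. Each class in $H_*(Y;\Z_2)$ is carried by each member of a sequence of compact sets $Q_m\subset C$ of bounded diameter which tend to infinity.
\item[(b)] There are a rank one system $\cO$ on $Y$ and $\sigma\in\bH_D(C;\cO)$ such that
\[
\cap\,\sigma:H^*(Y;\cL)\to\bH_{D-*}(C;\cL\otimes\cO)
\]
is an isomorphism for all $\cL$. Given $\eta>0$, each $\sigma_\F$ is indecomposable on $U(z,\eta|z|)$ for all $z\in C$ with $|z|$ large.
\end{enumerate}
\end{prop}

First let $C$ be any admissible set. Not all its points are null, since $H_0(C;\Z)\ne0$. Let $D$ be the largest of the numbers $D(x)$, and put
\[
C^*=\{x\in C: x\text{ is not null and }D(x)=D\},\qquad E=C\setminus C^*.
\]
The local homology of $C$ vanishes above degree $D$. Hence $\bH_q(V)=0$ for $q>D$ and open $V\subset C$, and $V\mapsto\bH_D(V)$ is a sheaf. Its stalks vanish on $E$.

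\begin{lem}\label{bdy}
\begin{enumerate}
\item $C^*$ is open, and an orientation at $x\in C^*$ is an orientation at all nearby points.
\item $E$ is extremal in $C$, and all its points are null.
\item If $E\ne\emptyset$, then $\dim E=\dim C-1$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $\tau$ be an orientation at $x\in C^*$, defined on $C\cap U(x,r)$. Fix $\F$, and let $Z$ be the set of points at which the germ of $\tau_\F$ is nonzero. This set is closed in $U(x,r)$, contains $x$, and lies in $C^*$. At $z\in Z$ the germ is a unit multiple of $(\tau_z)_\F$.

Suppose that $q\in C\cap U(x,r/2)$ is not in $Z$, and let $z\in Z$ be nearest to $q$. Then $(\tau_z)_\F$ vanishes on $U(z_t,t)$ for small $t$, where $z_t$ runs along a geodesic from $z$ to $q$. This contradicts $(*)$.

So $Z\supset C\cap U(x,r/2)$ for every $\F$. At a point $z$ of this ball, $\tau=u\cap\tau_z$, where $u$ is a section of a rank one system and is nonzero modulo every sequence of primes. Hence $u$ is a trivialization, and $\tau$ is an orientation at $z$.

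It follows that the local orientations mod $2$ glue to a class $[C^*]\in\bH_D(C^*;\Z_2)$. Cap product with $[C^*]$ is an isomorphism mod $2$ on every open subset of $C^*$, because it is one on stalks.

\smallskip
(2) Let $z$ be a local minimum point of $d_q|_E$, where $q\notin E$. Moving $q$ toward $z$ along a geodesic, we may assume $B(q,\ell)\cap E=\{z\}$, where $\ell=|qz|$. Suppose that $z$ is not critical for $d_q$ on $C$.

Cutting off $[C^*]$ gives a compactly supported chain whose boundary lies in $E\cup\{d_q\ge2\ell\}$. Apply the gradient flow of $d_q^2/2$ on $C$ for a short time. The boundary never enters $U(q,\ell)$, and it ends up disjoint from $B(q,\ell)$. We obtain a class of degree $D$ on a neighborhood of $B(q,\ell)$ which equals $[C^*]$ on $U(q,\ell)$. Its germ at $z$ is therefore nonzero, contradicting $z\in E$. So $E$ is extremal.

Now suppose that $z\in E$ is not null, so that $D(z)<D$. By (A2) there is $\xi\in\Sigma_zC\setminus\Sigma_zE$. For small $\eta$ and $t$, the balls $U(z_t,\eta t)$ in the direction $\xi$ miss $E$. On them $\tau_z$ mod $2$ equals $v\cap[C^*]$ with $\deg v=D-D(z)>0$. By tameness $v$ extends over the ball in $Y$. This again contradicts $(*)$.

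\smallskip
(3) Suppose $l=\dim E\le\dim C-2$. Choose $z\in E$ with $T_zE=\R^l$, and pass to a tangent model. Then
\[
K=\R^l\times K_0,\qquad T=T_zC=\R^l\times T_0,\qquad T_0=K(\Sigma_0),\qquad\dim\Sigma_0\ge1.
\]
The subcone $T_0=\{0\}\times T_0$ is tame. To see this, follow the retraction onto $T$ by the gradient flow of $(a,w)\mapsto-|a|$, which is concave and liftable.

Translations along $\R^l$ lift, being gradient flows of Busemann functions. Hence a set of the form $[0,\infty)\times Z$, with $[0,\infty)$ in a coordinate direction, has $\bH_*=0$. Indeed, for closed $Z$ any cycle can be pushed off any compact set, and the locally closed case follows from the exact sequence. The exact sequences then give isomorphisms
\[
\bH_{*+l}(\R^l\times V)\cong\bH_*(V),\qquad V\subset T_0\text{ open},
\]
compatible with restriction. Using dilations instead, we see that the boundary maps
\[
\bH_{*+1}((r,\infty)\cdot V)\to\bH_*(rV),\qquad V\subset\Sigma_0\text{ open},
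\]
are isomorphisms.

Since $z$ is null, the first formula shows that $T_0$ is null. By Lemma \ref{cont}(3) and both formulas, $[C^*]$ yields classes $\zeta_r\in H_*(r\Sigma_0;\Z_2)$, $r>0$. They are nonzero on every nonempty open subset of $r\Sigma_0$, and they all have the same image in $H_*(K;\Z_2)$.

By Theorem \ref{cone}(3), this image is carried by a point $y\in T_0\setminus\{o\}$. Put $r=|y|$. Both maps
\[
H_*(r\Sigma_0)\to H_*(T_0\cap B(o,r))\to H_*(K)
\]
are isomorphisms, the first because $T_0$ is null and the second because it is tame. So $\zeta_r$ itself is carried by $y$, and it vanishes on the nonempty open set $r\Sigma_0\setminus\{y\}$. This is a contradiction.
\end{proof}

Let $C'\subset C$ be nonempty, closed and convex. Call an open set $V\subset C$ \emph{stable} if it is obtained from open balls centered in $C'$ by unions and finite intersections. We call $C'$ a \emph{core} of $C$ if
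\begin{enumerate}
\item[(i)] every ray of $C$ starting in $C'$ stays in $C'$;
\item[(ii)] $H_*(V\cap C')\to H_*(V)$ is an isomorphism for all stable $V$ and all coefficients.
\end{enumerate}
A core of a core is a core.

\begin{lem}\label{core}
Let $C'$ be a core of $C$.
\begin{enumerate}
\item $d(z,C')=o(|z|)$ as $z\to\infty$ in $C$.
\item The inclusion induces isomorphisms on $H^*$ and $\bH_*$.
\item Given $\eta>0$, let $s\in C'$ with $|s|$ large, and put $a=\eta|s|$. Then the restriction $\bH_*(C'\cap U(s,a))\to\bH_*(C'\cap U(s,a/4))$ factors through $\bH_*(C\cap U(s,a))$, compatibly with cap products by $H^*(U(s,a))$.
\end{enumerate}
\end{lem}

\begin{proof}
Geodesics from a point of $C'$ to points $z_m\to\infty$ of $C$ subconverge to a ray, which lies in $C'$. So (1) follows from the Toponogov comparison.

For $H^*$, (2) follows from (ii) with $V=C$ and Lemma \ref{ghost}. For $\bH_*$, let $V_R$ be the union of the balls $C\cap U(s,|s|/2)$ with $s\in C'$ and $|s|>R$. It misses $\{|z|\le R/2\}$. By (1) it contains $C\cap\{|z|\ge2R\}$ for large $R$. Hence
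\[
\bH_*(C)=\varprojlim H_*(C,V_R)=\varprojlim H_*(C',C'\cap V_R)=\bH_*(C').
\]

For (3), let $W=C\cap U(s,a/2)$. Let $V$ be the union of the balls of radius $a/20$ centered in $C'\setminus U(s,a/3)$. It misses $U(s,a/4)$, and by (1) it contains $W\setminus U(s,2a/5)$. Cutting off cycles gives the required map
\begin{multline*}
\bH_*(C\cap U(s,a))\to H_*(W,W\cap V)\\
\cong H_*(C'\cap W,\,C'\cap W\cap V)\to\bH_*(C'\cap U(s,a/4)).\qedhere
\end{multline*}
\end{proof}

\begin{proof}[Proof of Proposition \ref{soul}]
The gradient flow of $-b$ shows that $C\subset Y$ induces isomorphisms on $H_*$ and $H^*$. It does not increase the diameter of a set carrying a class.

Let $S$ be an admissible core of $C$, beginning with $S=C$, and let $E\subset S$ be as in Lemma \ref{bdy}.

\smallskip\noindent
\emph{Case} I. $E\ne\emptyset$.

By Lemma \ref{bdy} and (A3), $E$ contains a boundary stratum $F$ of $S$. All points of $F$ are null, and $d_F$ is concave. We claim that each nonempty set $S^t=\{z\in S:d_F(z)\ge t\}$, $t>0$, is a core of $S$.

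Condition (i) holds because a nonnegative concave function is nondecreasing along rays. Since the chain complex has acyclic stalks on $F$, we have
\begin{equation}\label{offF}
H_*(V\setminus F)\cong H_*(V)\quad\text{for every open }V\subset S.
\end{equation}
If $V$ is stable, the gradient flow of $\min(d_F,t)$ retracts $V\setminus F$ onto $V\cap S^t$ within $V\setminus F$. It lifts by Lemma \ref{flow}. This proves (ii).

Moreover, apply \eqref{offF} to the $1$-neighborhood of a compact set $Q\subset S$, and then apply the flow, which is short. We see that a class carried by $Q$ is carried by a compact subset of $S^t$ of diameter at most $\operatorname{diam}Q+2$.

If $d_F$ has a maximum, replace $S$ by the maximum set, which is admissible and of smaller dimension, and repeat. If $d_F$ has no maximum, the sets $S^t$ leave every compact set as $t\to\sup d_F$. By Lemma \ref{core}(2), every class in $\bH_*(C)$ then vanishes on every bounded set, and so is zero. The diameters above have increased only finitely many times. Thus (a) holds.

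\smallskip\noindent
\emph{Case} II. $E=\emptyset$.

Any two orientations at a point differ by a unique isomorphism of their rank one systems. So by Lemma \ref{bdy}(1) the systems $\cO_x$ glue to a system $\cO$ near $S$, and the classes $\tau_x$ glue to $\sigma\in\bH_D(S;\cO)$. As $H^1(Y;\Z_2)\cong H^1(S;\Z_2)$, the system $\cO$ extends over $Y$.

Cap product with $\sigma$ is an isomorphism on stalks, hence on $H^*(S)$. Lemma \ref{core}(2) now gives the first assertion of (b).

Suppose that $\sigma_\F$, as a class on $C$, is decomposable on $U(z,\eta|z|)$ with $|z|$ large. By Lemma \ref{core}(1) and (3), we get $\sigma_\F=v\cap\sigma'$ on some ball in $S$, where $\sigma'$ is a class on that ball of degree greater than $D$. Then $\sigma'=0$, whereas $\sigma_\F$ has nonzero germs. This contradiction proves (b).
\end{proof}

\section{Rescaling argument}

From now on we suppose that Theorem \ref{cone} is false in dimension $n$. Let $\cB$ be the Gromov--Hausdorff closure of the set of those $\Sigma$ for which it fails in some model. Then $\cB$ is compact.

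Write $\Sigma\le\Sigma'$ if there is a noncontracting map $\Sigma\to\Sigma'$. This relation is closed. It is a partial order, because a noncontracting self-map of a compact metric space is a surjective isometry. By compactness and Zorn's lemma, every element of $\cB$ lies below a maximal one. Fix a maximal $\Sigma_\infty\in\cB$ which has the largest dimension occurring in $\cB$.

The next lemma replaces the increase of dimension in \cite[Theorem 4.1]{Y2} by an increase in this order. It also provides a map comparing the two limits.

\begin{lem}\label{rescale}
For every $\e\in(0,1/10]$ there is $\e'>0$ with the following property. Let $(M_i,p_i)$ be a model with limit $K=K(\Sigma)$, where $d_{GH}(\Sigma,\Sigma_\infty)<\e'$. Let $\Xi\subset\Sigma$ be finite and $\e'$-dense. Then there are $x_i\to o$ and $\delta_i\to0$ such that the limit $(Y,x)$ of $(\delta_i^{-1}M_i,x_i)$ satisfies:
\begin{enumerate}
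\item Theorem \ref{cone} holds in every tangent model of $Y$.
\item There are convex functions $b_\xi$ on $Y$, $\xi\in\Sigma$, with $b_\xi(x)=0$. They are $1$-Lipschitz, and the negative of the supremum of any family of them is liftable. From each point issues a ray, called a $\xi$-ray, along which $b_\xi$ grows at unit rate.
\item There are diffeomorphisms $\Phi_i:\delta_i^{-1}M_i\to M_i$ converging to a proper short map $\Phi:Y\to K$ with $\Phi(x)=o$. They identify the groups of $\Phi^{-1}(Z)$ with those of $Z$, for every locally closed $Z\subset K$.
\item $b_\xi(z)\le\langle\Phi z,\xi\rangle$ for all $z\in Y$ and $\xi\in\Sigma$.
\item If $|z|>1$, then $|\Phi z|\ge(1-\e)|z|$, and $\langle\Phi z,\xi\rangle\le b_\xi(z)+\e|z|$ for all $\xi\in\Xi$.
\end{enumerate}
\end{lem}

\begin{proof}
Take $\theta>0$ with $\theta+\sqrt{2\theta}<\e$. By compactness and maximality we can choose $\e'<\theta/4$ so that the following holds. Any noncontracting map from a space $2\e'$-close to $\Sigma_\infty$ into a member of $\cB$ increases distances by less than $\theta/4$ and has $\theta/4$-dense image.

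\smallskip\noindent
\emph{Choice of $x_i$ and $\delta_i$.}
Let $L_i\to\infty$ so slowly that $\kappa_iL_i^2\to0$ and $B(p_i,2L_i)$ is $o(1)$-close to $B(o,2L_i)$. For $\xi\in\Sigma$, let $\xi_i\in M_i$ correspond to $L_i\xi$. Put $b^y_\xi(z)=|y\xi_i|-|z\xi_i|$. Call $z$ \emph{$y$-regular} if there is $u\in\Xi$ with
\begin{equation}\label{reg}
b_\xi^y(z)\ge(\cos|u\xi|-\theta)\,|yz|\qquad\text{for all }\xi\in\Xi.
\end{equation}
Choose $\nu_i\to0$ so small that $\nu_i^{-1}M_i$ converges smoothly to $\R^n$ for any base points in $B(p_i,1)$. Let $\delta_i(y)$ be the supremum of $\nu_i$ and of the distances $|yz|\le1$ for which $z$ is not $y$-regular. Since $M_i\to K$, we have $\delta_i(p_i)\to0$. Take $\Lambda_i\to\infty$ with $\Lambda_i\delta_i(p_i)\to0$.

Starting from $p_i$, replace the current point $y$ by $y'$ whenever
\[
|yy'|\le\Lambda_i\delta_i(y)\quad\text{and}\quad\delta_i(y')\le\delta_i(y)/2.
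\]
As $\delta_i(\cdot)\ge\nu_i$, this stops at a point $x_i$, and $|p_ix_i|\le2\Lambda_i\delta_i(p_i)\to0$. Put $\delta_i=\delta_i(x_i)$ and $b_\xi=\lim\delta_i^{-1}b_\xi^{x_i}$. Then (2) is clear.

\smallskip\noindent
\emph{Proof of} (1).
If $\delta_i\le2\nu_i$ for almost all $i$, the convergence to $Y=\R^n$ is smooth and (1) is elementary. Otherwise we show that $\Sigma_yY\notin\cB$ for all $y\in Y$.

Suppose $\Sigma_yY\in\cB$, and take $y_i\to y$. By the choice of $x_i$ we have $\delta_i(y_i)>\delta_i/2>\nu_i$. So there is a point $z_i$ which is not $y_i$-regular, with $\delta_i/2<|y_iz_i|\le1$. Let $w$ and $\iota(\xi)$ be the directions at $y$ of limits of the geodesics $y_iz_i$ and $y_i\xi_i$.

The comparison angles $\tilde\angle\xi_iy_i\xi_i'$ tend to $|\xi\xi'|$, so $\iota:\Xi\to\Sigma_yY$ is noncontracting. By the choice of $\e'$, some $u\in\Xi$ satisfies $\angle(w,\iota\xi)\le|u\xi|+\theta/2$ for all $\xi\in\Xi$. By the monotonicity of comparison angles,
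\[
\tilde\angle z_iy_i\xi_i\le|u\xi|+\theta/2+o(1).
\]
This implies \eqref{reg} for $y_i$ and $z_i$, a contradiction.

\smallskip\noindent
\emph{Construction of $\Phi$.}
Smooth $d_{x_i}^2/2$ by convolution \cite{GW}, and cut it off outside $B(x_i,L_i/2)$. Let $\Phi_i$ be its gradient flow at time $t_i=\log(1/\delta_i)$. For each $i$ the errors due to smoothing can be made as small as we please, so we neglect them.

Let $z(t)$ and $z'(t)$ be trajectories in a ball of fixed radius about $x_i$, and put $m=\max(|x_iz|,|x_iz'|)$. Then
\[
\tfrac d{dt}m\le m,\qquad
\tfrac d{dt}|zz'|\le(1+o(1)m^2)\,|zz'|,\qquad
\tfrac d{dt}b^{x_i}_\xi(z)\ge b^{x_i}_\xi(z)-o(1)m^2,
\]
where $o(1)\to0$ as $i\to\infty$. The second inequality is the Hessian comparison. For the third, note that the gradient is a convex combination of vectors $-|x_iz|v$ with $v$ a direction to $x_i$. The function $b_\xi^{x_i}$ is convex up to $o(1)$ and vanishes at $x_i$, which gives the inequality.

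If the trajectories start in $B(x_i,R\delta_i)$, then $m\le Re^t\delta_i$. Hence
\[
\int_0^{t_i}m^2\,dt\le\int_0^{t_i}e^{t_i-t}m^2\,dt\le R^2.
\]
Integrating the inequalities, we find that $\Phi_i$ converges to a short map $\Phi$ with $\Phi(x)=o$, and that (4) holds.

If $|z|>1$, then $z$ is a limit of $x_i$-regular points. So for some $u\in\Xi$,
\[
b_\xi(z)\ge(\cos|u\xi|-\theta)|z|\qquad(\xi\in\Xi).
\]
Taking $\xi=u$ and using (4) gives $\langle\Phi z,u\rangle\ge(1-\theta)|z|$. Since $|\Phi z|\le|z|$, the point $\Phi z$ is within $\sqrt{2\theta}\,|z|$ of $|z|u$. This gives (5), and $\Phi$ is proper.

Finally, $\Phi_i$ is a diffeomorphism, so by (5) the image $\Phi_i(B(x_i,R\delta_i))$ contains $B(x_i,R/2)$ for $R>1$ and almost all $i$. Thus $\Phi_i$ matches the bounded sequences of the two models. It maps a chain with support $Q$ to a chain with support $\Phi(Q)$, and similarly for cochains. This proves (3).
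\end{proof}

\section{Proof of Theorem \ref{cone}}

Let $K(\Sigma)$ be the limit of a model, and $T$ a tame subcone. Put
\begin{gather*}
A=\{a\in\Sigma:|a\xi|\ge\pi/2\text{ for all }\xi\in\Sigma\cap T\},\qquad
\beta(w)=\sup_{\xi\in\Sigma\cap T}\langle w,\xi\rangle,\\
P=B(o,1)\cup\{w:\langle w,a\rangle\le|w|/2\text{ for all }a\in A\}.
\end{gather*}
By compactness there is $c\in(0,1]$, depending only on $K$ and $T$, such that
\[
P\subset P':=B(o,1)\cup\{\beta(w)\ge c|w|\}.
\]
The maps $\rho_s$ are short and fix $T$. So they do not decrease $\beta$ and do not increase $|w|$. Hence they deform $P'$ properly into $T$ within $P'$.

Now suppose that Lemma \ref{rescale} applies with some $\e\le1/10$. Choose $\Xi$ to contain $\e$-dense subsets of $A$ and of $\Sigma\cap T$. On $Y$ put
\[
b=\max\Bigl(0,\ \sup_{a\in A}b_a\Bigr),\qquad C=\{b=0\}\ni x.
\]
Proposition \ref{soul} applies to $b$. Parts (4) and (5) of Lemma \ref{rescale} give, respectively,
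\begin{equation}\label{sandwich}
\Phi^{-1}(T)\subset C\quad\text{and}\quad C\subset\Phi^{-1}(P).
\end{equation}

Let $\xi\in\Sigma\cap T$, and let $\gamma$ be a $\xi$-ray from $z$. Then
\[
\langle\Phi\gamma(t),\xi\rangle\ge t+b_\xi(z),\qquad|\Phi\gamma(t)|\le t+|z|.
\]
So $\Phi\gamma(t)$ is within $o(t)$ of $t\xi$, and $b(\gamma(t))\le o(t)$. By convexity,
\begin{equation}\label{mono}
b\text{ is nonincreasing along every $\xi$-ray, for }\xi\in\Sigma\cap T.
\end{equation}
If $z=x$, then $\Phi\gamma(t)=t\xi$ and $\gamma\subset C$.

\begin{lem}\label{one-two}
If $\Sigma$ is close enough to $\Sigma_\infty$, then parts (1) and (2) of Theorem \ref{cone} hold for every tame $T$.
\end{lem}

\begin{proof}
Take $\e=1/10$. By \eqref{sandwich} we have maps
\[
\bH_*(T)\xrightarrow{\ \alpha\ }\bH_*(C)\xrightarrow{\ \pi\ }\bH_*(T).
\]
Here $\alpha$ is induced by inclusion, and $\pi$ by the inclusion into $P$ followed by $\rho$. (To apply $\rho$, cut off a cycle at a large radius and use $\bH_*(T)=\bH_*(T\cap U(o,1))$.) Both maps commute with cap products by $H^*(K)=H^*(Y)$, and $\pi\alpha$ is the identity.

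In case (a) of Proposition \ref{soul}, $T$ is therefore null. In case (b), $\alpha\pi\sigma=e\cap\sigma$ for some $e\in H^0(Y;\Z)=\prod_\omega\Z$. Thus $\alpha\pi$ is multiplication by $e$ for all coefficients. It is idempotent, so $e=0$ or $e=1$. If $e=0$, then $T$ is null. If $e=1$, then $\alpha$ is an isomorphism and $\tau=\pi\sigma$ is an orientation. This proves (1).

For (2), recall that the orientation is unique up to isomorphism, and that $\alpha\tau=\sigma$. Suppose $\tau_\F$ is decomposable on $U(R\xi,\eta R)$. Let $\gamma$ be a $\xi$-ray from $x$. Since $\Phi$ is short, it maps $U(\gamma(R),\eta R)$ into $U(R\xi,\eta R)$. So $\sigma_\F$ is decomposable on $U(\gamma(R),\eta R)$. For large $R$ this contradicts Proposition \ref{soul}(b).
\end{proof}

\begin{proof}[Proof of Theorem \ref{cone}]
Take counterexamples $(K_j,T_j)$ with $K_j=K(\Sigma_j)$ and $\Sigma_j\to\Sigma_\infty$. By the choice of $\Sigma_\infty$, this convergence does not collapse. By Lemma \ref{one-two} we may assume that each $T_j$ is null, and that some $\zeta_j\in H_*(K_j;\Z_2)$ is carried by no point of $T_j\setminus\{o\}$.

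Form the iterated model, with limit $K=K(\Sigma_\infty)$. The subcone $T=\lim T_j$ is tame, and it is null by Lemma \ref{cont}. By \eqref{ball}, the $\zeta_j$ define a class $\zeta\in H_*(K;\Z_2)$. Make the construction above for $(K,T)$, this time with $\e=c/10$.

We claim that $\bH_*(C)=0$. The deformation $\rho_s$ shows that the map
\[
\bH_*(C)\to\bH_*(\Phi^{-1}P')=\bH_*(P')
\]
factors through $\bH_*(T)=0$. So it suffices to show that this map is injective. By Lemma \ref{rescale}(5), outside a compact set every $z\in\Phi^{-1}P'$ satisfies
\[
\max_{\xi\in\Xi\cap T}b_\xi(z)\ge\beta(\Phi z)-2\e|z|\ge c|z|/2.
\]

The gradient flow of $-b$ does not decrease $b_\xi$ for $\xi\in\Xi\cap T$. Indeed, let $w$ be a point on a $\xi$-ray from $z(t)$. By \eqref{mono} and \eqref{evi}, the distance from $w$ has nonpositive derivative along the flow at time $t$. Also $b_\xi\ge b_\xi(w)-d_w$, with equality at $z(t)$.

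Hence the retraction onto $C$ given by this flow is proper on $\Phi^{-1}P'$. It lifts on compact sets and fixes $C$. So it gives a left inverse of the map above, and the claim follows.

Thus case (a) of Proposition \ref{soul} holds, and $\zeta$ is carried by the sets $\Phi(Q_m)\subset P$. They have bounded diameter and tend to infinity. After passing to a subsequence, their directions converge to some $v\in\Sigma_\infty$ with $\beta(v)\ge c$.

By (A4), choose a strictly concave function near $v$ which has a compact superlevel set $N\subset U(v,c/2)$ containing $v$ in its interior. Then $\beta>0$ on $N$. For large $m$, the set $\Phi(Q_m)$ lies in the interior of a dilate of $N$. Fix such an $m$, dilate the function accordingly, and transplant it to $K_j$.

For almost all $j$ we obtain a liftable, strictly concave function with a compact superlevel set which carries $\zeta_j$. Its gradient flow contracts this set to the maximum point $y_j$. So $\zeta_j$ is carried by $y_j$, and hence by $\rho(y_j)\in T_j$. Moreover $\langle y_j,\xi\rangle>0$ for some $\xi\in\Sigma_j\cap T_j$, so $\rho(y_j)\ne o$. This contradicts the choice of $\zeta_j$.
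\end{proof}

\section{The fibres of a collapsing sequence}

Consider a model whose limit is a cone $K$ of positive dimension. The function $-|w|=\min_\xi(-\langle w,\xi\rangle)$ is concave and liftable. Its gradient flow shows that $T=\{o\}$ is tame and that $\bH_*(T)=H_*(K)$. This group is not zero, so $T$ has an orientation by Theorem \ref{cone}.

By \eqref{ball}, we obtain classes $\tau_i\in H_d(B(p_i,1);\cO_i)$ with the following property: for every sequence $(\cL_i)$, cap product with $\tau_i$ is an isomorphism on $H^*(B(p_i,1);\cL_i)$ for almost all $i$. Choosing $\cL_i$ to violate this whenever possible, we conclude:
\begin{equation}\label{PD}
B(p_i,1)\text{ is a Poincar\'e complex for almost all }i.
\end{equation}

\begin{proof}[Proof of Theorem \ref{main}]
Choose $r_p$ so that $d_p$ has no critical points on $B(p,r_p)\setminus\{p\}$. For fixed $0<r'<r\le r_p$ and large $i$, the balls $B(p_i,r')$ and $B(p_i,r)$ are then homeomorphic.

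Suppose that $B(p_i,r)$ fails to be a Poincar\'e complex for infinitely many $i$. Choose $r_j\to0$ and such indices $i(j)$, growing fast enough that $r_j^{-1}M_{i(j)}$ is a model with limit $T_pX$ whose unit balls are homeomorphic to $B(p_{i(j)},r)$. This contradicts \eqref{PD}. Since the ball is connected and has nonempty boundary, $d_i<n$. This proves (1).

For (2), replace the ball by a homeomorphic smooth domain $B$, and embed $B$ in a high-dimensional space $\R^N$. Let $W$ be its normal disk bundle. By Spivak's theorem \cite{Sv}, the homotopy fibre of $\partial W\to W$ is a homotopy $(N-d_i-1)$-sphere. It is also the join of $S^{N-n-1}$ with the homotopy fibre of $\partial B\to B$. This gives (2).
\end{proof}

\begin{proof}[Proof of Corollaries \ref{cor:soul} and \ref{cor:int}]
For Corollary \ref{cor:soul}, note that $d_p$ has no critical points outside a compact set. Repeat the preceding proof with $r_j\to\infty$, $\kappa_{i(j)}r_j^2\to0$, and the asymptotic cone of $X$ in place of $T_pX$.

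For Corollary \ref{cor:int}, let $p_i$ and $q_i$ converge to the endpoints. The functions $d_{p_i}$ and $-d_{q_i}$ have a common gradient-like vector field outside small balls about these points. So $M_i$ is the union of $B(p_i,r)$ and a domain homeomorphic to $B(q_i,r)$. Now apply Theorem \ref{main}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{four}]
Write $M_i=B\cup B'$ as in Corollary \ref{cor:int}. The common boundary is a closed $3$-manifold, so $\chi(M_i)=\chi(B)+\chi(B')$.

By Poincar\'e duality mod $2$, a connected Poincar\'e complex of dimension $0$, $1$, $2$ or $3$ has Euler characteristic $1$, $0$, at most $2$, or $0$, respectively. Hence $\chi(M_i)\le4$.

If $M_i$ is simply connected, its intersection form has rank at most two. The list now follows from Freedman's classification \cite{FQ}.

Conversely, both $D^4$ and the Hopf disk bundle over $S^2$ carry nonnegatively curved metrics which are products near a round boundary sphere \cite{Ch}. Join two such pieces by a cylinder $S^3\times[0,L]$, rescale by $1/L$, and let $L\to\infty$. This collapses $S^4$, $\CP^2$ and $\CP^2\#(\pm\CP^2)$ to an interval. For $S^2\times S^2$, take the product of a thin capped cylinder and a small round sphere. In each case the two halves are disk bundles.
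\end{proof}

The gap between Theorem \ref{main} and a complete soul theorem for collapsing is the following.

\begin{prob}
In Theorem \ref{main}, is $B(p_i,r)$ homotopy equivalent to a closed manifold? Is it homeomorphic to a disk bundle over one?
\end{prob}

\end{document}
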